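# The spectral gap of the open ASEP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotics of the spectral gap of the asymmetric simple exclusion process with open boundaries, for every fixed asymmetry and throughout the phase diagram. In the maximal current phase the gap is asymptotic to an explicit constant times $N^{-3/2}$, and on the coexistence line to an explicit constant times $N^{-2}$. In the low and high density phases it has a positive limit, which takes four different analytic forms. This proves predictions of de Gier–Essler and Godreau–Prolhac. A known symmetry of the transfer matrix is rederived by rewriting the process as Borodin's stochastic IRF model, with one reservoir absorbed into the dynamic parameter.

## 1. Results

In the open ASEP on $\{1,\dots,N\}$, particles jump right at rate $1$ and left at rate $q\in[0,1)$, subject to exclusion. At site $1$ they enter at rate $\alpha>0$ and leave at rate $\gamma\ge0$. At site $N$ they leave at rate $\beta>0$ and enter at rate $\delta\ge0$. There are unique $a,b\ge0$ and $c,d\in(-1,0]$ with
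$$\alpha=\frac{1-q}{(1+a)(1+c)},\quad \gamma=-ac\,\alpha,\qquad \beta=\frac{1-q}{(1+b)(1+d)},\quad\delta=-bd\,\beta .$$
Let $M$ be the generator, acting on measures. The spectral gap is
$$\Delta_N=\min\{-\operatorname{Re}\lambda:\ \lambda\ne0\text{ is an eigenvalue of }M\}.$$
All rates are fixed as $N\to\infty$. By particle–hole symmetry it suffices to treat $b\le a$.

For $m\in\{0,1,2\}$ and $\theta\in(0,\pi)$ put
$$W=\frac{\pi+(1-m)(\pi-\theta)}{\sin\theta}\,e^{i\theta},\qquad s=\sqrt W,\qquad \kappa=|W|^{m-1}e^{-\operatorname{Re}W},$$
with $s$ in the first quadrant. Put $\Lambda(y)=\log(1+\kappa y^{2-2m}e^{-y^2})$ and
$$C_m=\max_{0<\theta<\pi}\Big\{-\operatorname{Re}\Big(\frac{s^3}3+(1-m)s\Big)-\frac1{8\pi}\int_{\mathbb R}(y^2+m-1)\Lambda(y)\,dy\Big\}.\tag{1}$$

**Theorem 1 (maximal current phase and its boundary).** Let $b\le a\le1$, and let $m$ be the number of the parameters $a,b$ that equal $1$. Then $C_m>0$ and
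$$\lim_{N\to\infty}N^{3/2}\Delta_N=(1-q)\,C_m .$$

After an integration by parts, $C_0$ is the constant of [GP1], where it is evaluated as $3.57806\ldots$

Let $f(u)=1/(1+u)$, and for a triple $\mathbf u$ let $E(\mathbf u)=1+f(a)-f(u_1)-f(u_2)-f(u_3)$.

**Theorem 2 (low density phase and coexistence line).** Let $a>1$ and $b\le a$. Then $\Delta_N\to(1-q)E(\mathbf u^*)$, with $\mathbf u^*$ as follows. For $q=0$ only regions I and II occur.

| Region | Condition | $\mathbf u^*$ |
|---|---|---|
| I | $b\ge\max(a^{-1/3},q^2a)$ | $(1/b,\sqrt{ab},\sqrt{ab})$ |
| II | $b\le a^{-1/3},\ a\le q^{-3/2}$ | $(a^{1/3},a^{1/3},a^{1/3})$ |
| III | $q^{1/2}\le b\le q^2a$ | $(1/b,\ b/q,\ qa)$ |
| IV | $b\le q^{1/2},\ a\ge q^{-3/2}$ | $(q^{-1/2},q^{-1/2},qa)$ |

If the inequalities in row I or row II are strict, then
$$\frac{\Delta_N}{1-q}=E(\mathbf u^*)+\frac{k^2\pi^2}{(U-U^{-1})N^2}+O(N^{-3}),\tag{2}$$
with $(k,U)=(1,\sqrt{ab})$ in I and $(k,U)=(2,a^{1/3})$ in II. In particular, on the coexistence line $a=b>1$,
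$$\Delta_N=\frac{(1-q)\pi^2}{(a-a^{-1})N^2}+O(N^{-3}).$$

### Previous work

De Gier and Essler [dGE1, dGE2] used the Bethe ansatz to predict the gap outside the maximal current phase, including a subdivision into four regions. Godreau and Prolhac predicted the maximal current constant for the TASEP ($q=\gamma=\delta=0$) [GP1], and its analogues at the edge of that phase [GP2]. These derivations are not rigorous. In particular, the solution of the Bethe equations that gives the gap is identified from numerics on small systems.

The rigorous bounds I know of come from mixing times, through $\Delta_N\gtrsim1/t_{\rm mix}$.

- In the low and high density phases $t_{\rm mix}\asymp N$ [GNS], which gives only $\Delta_N\gtrsim1/N$.
- For the TASEP, $t_{\rm mix}\asymp N^{3/2}$ in the maximal current phase [S, SS], and $t_{\rm mix}\asymp N^2$ on the coexistence line [ES].
- For $q>0$, the triple point is treated in [FS].

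Part of the spectrum is also accessible on the special surfaces $abq^n=1$ [Sch].

The new contribution is a proof of the sharp asymptotics for all parameters. To my knowledge this is new even for the TASEP. For $q>0$, I know of no earlier proof even of the exponent $3/2$ inside the maximal current phase.

### Method

Borodin [B] normalized the dynamical $R$-matrix so that it becomes stochastic, obtaining exclusion dynamics with height-dependent rates. In §3 we write the open ASEP in a basis of signed product measures. The bulk weights become Borodin's, and the left reservoir becomes a wall that conserves the dynamic particles. A computation with one dynamic particle then gives the symmetry of the transfer matrix that leads to a scalar functional equation (§4).

The change of basis is a form of Baxter's vertex–IRF correspondence, and is related to the shock measures of [Sch]. The transfer matrix identities are known in other forms. The functional equation is that of Lazarescu and Pasquier [LP]; see also [CN].

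The main difficulty is to decide which of its exponentially many solutions gives the gap. The gap is a simple eigenvalue (§2), so its solution depends continuously on the parameters. We identify it in one degenerate limit (§5) and follow it through the phase diagram (§§6–8). Continuity arguments of this kind go back to Yang and Yang [YY].

**Notation.** Throughout $N\ge2$. Put $(z)_\infty=\prod_{n\ge0}(1-q^nz)$ and $(z_1,z_2,\dots)_\infty=\prod_i(z_i)_\infty$, and
$$F(x)=(1-ax)(1-bx)(1-cx)(1-dx),\qquad D(x)=F(x)F(1/x),$$
$$h(x)=2+x+1/x,\qquad \mathfrak b_u(x)=\frac{1-ux}{1-x/u}.$$
The *$\sigma$-path* keeps $a,b$ fixed and replaces $(q,c,d)$ by $(\sigma q,\sigma c,\sigma d)$, $0\le\sigma\le1$. It starts at the TASEP. In formulas along it, $q,c,d$ denote the current values.

## 2. The gap is a Perron eigenvalue

**Lemma 3.** The number $-\Delta_N$ is an algebraically simple eigenvalue of $M$, and $0<\Delta_N\le1+q+\alpha+\beta+\gamma+\delta$. The function $\alpha+\beta+\gamma+\delta+(N-1)q-\Delta_N$ is convex in the logarithms of the nonzero rates.

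*Proof.* On functions the generator is $\mathcal L\varphi=\sum_i\rho_i(\varphi\circ\Phi_i-\varphi)$. Here the $\rho_i$ are the rates, and each $\Phi_i$ sorts a pair of neighbouring sites or resets a boundary site.

Consider pairs $\eta<\eta'$ that differ at one site, that is, configurations with one second class particle. Each $\Phi_i$ maps such a pair to another such pair or merges it. Put $\nabla\varphi(\eta,\eta')=\varphi(\eta')-\varphi(\eta)$. Then $\nabla\mathcal L=\mathcal L_2\nabla$, where $\mathcal L_2=\sum_i\rho_i(J_i-1)$ generates the pair process killed on merging, and the $J_i$ are $0$–$1$ matrices.

The pair process is irreducible, even using only right jumps, entries on the left and exits on the right. Indeed, inject particles and let them overtake until the second class particle is at site $1$, and then empty the other sites. From there, build any desired configuration to its right by further overtaking, move it to its place, and fill the sites to its left.

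So $\mathcal L_2$ has a simple negative eigenvalue whose real part exceeds that of all others. The range of $\nabla$ is invariant and contains $\nabla(\text{particle number})=1$. Hence it contains the Perron vector. Since $\ker\nabla$ consists of the constants, the Perron eigenvalue is $-\Delta_N$, and it is simple for $M$.

The Perron eigenvalue is at least every diagonal entry. A state with no other particles gives the upper bound. Finally, $\sum_i\rho_i-\Delta_N$ is the spectral radius of $\sum_i\rho_iJ_i$. By Kingman's theorem [K], a nonnegative matrix with log-convex entries has log-convex spectral radius. ∎

Bounded convex functions are locally Lipschitz. This gives two facts.

- **(L1)** Locally, and uniformly in $N$, $\Delta_N$ is Lipschitz in $a>0$, and Lipschitz and semiconcave in $b>0$. So the left $b$-derivative of any subsequential limit is at least its right $b$-derivative.
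- **(L2)** Along the $\sigma$-path, locally in $\sigma\in(0,1]$, $\Delta_N$ is Lipschitz with constant $O(N)$.

## 3. The open ASEP as a stochastic IRF model

Let $\mathsf m$ be the two-site generator, so $\mathsf m|10\rangle=|01\rangle-|10\rangle$ and $\mathsf m|01\rangle=q(|10\rangle-|01\rangle)$. The gate
$$R(x,y)=1+\frac{x-y}{x-qy}\,\mathsf m$$
acts on neighbouring sites that carry rapidities $x,y$, and exchanges these rapidities. It satisfies the Yang–Baxter equation and $R(x,y)R(y,x)=1$. Put
$$K(x)=(1-ax)(1-cx)+(1-x^2)\begin{pmatrix}-1&-ac\\1&ac\end{pmatrix},$$
$$\bar K(x)=(1-bx)(1-dx)+(1-x^2)\begin{pmatrix}bd&1\\-bd&-1\end{pmatrix},$$
$$L(x)=\begin{pmatrix}1+bd-qx(b+d)&1-q^2x^2\\-bd(1-q^2x^2)/q&qx^2(1+bd)-(b+d)x\end{pmatrix}.$$
Direct multiplication shows that $K(x)K(1/x)$ and $\bar K(x)\bar K(1/x)$ are scalars with product $D(x)$, and that
$$\frac{1-qx^2}{1-q^2x^2}\operatorname{tr}_2\big(L_2(x)R(1/x,x)\big)=\bar K_1(x).\tag{3}$$

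Give the sites rapidities $\xi_1,\dots,\xi_N$, and add a site $N+1$ with rapidity $x$. With $R_j$ acting on sites $j,j+1$, define
$$\mathbf U_N(x)=R_N(1/x,\xi_N)\cdots R_1(1/x,\xi_1)\,K_1(x)\,R_1(\xi_1,x)\cdots R_N(\xi_N,x),$$
$$\mathbf T(x)=\frac{1-qx^2}{1-q^2x^2}\operatorname{tr}_{N+1}\big(L_{N+1}(x)\mathbf U_N(x)\big).$$
Up to a scalar factor and the sign of the rapidities, this is the standard transfer matrix of the open ASEP. We use Sklyanin's theorem that $[\mathbf T(x),\mathbf T(y)]=0$ for all $x,y$; see [Sk], and [CRV] for this model. By the Yang–Baxter equation, conjugating $\mathbf T$ by $R_j(\xi_j,\xi_{j+1})$ exchanges $\xi_j$ and $\xi_{j+1}$. We call this *covariance*.

Write
$$\mathbf T(x)=\frac{(1-qx^2)\,\mathbf t(x)}{(1-q^2x^2)\,\Pi(x)},\qquad\Pi(x)=\prod_j(1-qx/\xi_j)(1-qx\xi_j).$$
Then $\mathbf t$ is a polynomial in $x,q,a,b,c,d$. The factor $1/q$ in $L$ is harmless, because it multiplies terms in which site $N+1$ is emptied by a left jump, and these carry a factor $q$.

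**Proposition 4.** Let all $\xi_j=-1$. Then:

1. $\mathbf T(\pm1)=F(\pm1)$, and $\mathbf T(x)/F(x)=1+\frac{2(1+x)}{1-q}M+O((1+x)^2)$.
2. $\mathbf T(x)\mathbf T(1/x)-D(x)=O((1+x)^{2N+2})$.
3. $\mathbf T(0)=1+abcd\,q^{N-1}$. For $q>0$ we have $\mathbf T(x)=\omega(x)\mathbf T(1/(qx))$, where
$$\omega(x)=\frac{q^3x^4(1-x^2)}{1-q^2x^2}\Big(\frac{h(x)}{h(qx)}\Big)^N .$$

*Proof of 1 and 2.* At $x=\pm1$ the matrix $K$ is scalar and the gates cancel in pairs. The expansion at $-1$ follows by expanding each factor and using (3) for the two gates $R_N$.

For general $\xi$, (3) gives $\mathbf T(\xi_N)=\bar K_N(\xi_N)\mathbf U_{N-1}(\xi_N)$ and $\mathbf T(1/\xi_N)=\mathbf U_{N-1}(1/\xi_N)\bar K_N(1/\xi_N)$. Their product is $D(\xi_N)$. By covariance, $\mathbf T(x)\mathbf T(1/x)-D(x)$ vanishes at all $\xi_j^{\pm1}$. It is invariant under $x\mapsto1/x$, so its zero at $-1$ is at least double. Now let all $\xi_j\to-1$. ∎

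For part 3 we use the dynamic model. Put $\langle z\rangle=|0\rangle-z|1\rangle$. Given a word in the letters $\circ,\bullet$, attach to each site the numbers
$$\mathsf a=a\,q^{\#\{\bullet\text{ to its left}\}},\qquad\mathsf c=c\,q^{\#\{\circ\text{ to its left}\}}.$$
A site with rapidity $y$ gets the measure $\langle y/\mathsf a\rangle$ if its letter is $\circ$, and $\langle y/\mathsf c\rangle$ if it is $\bullet$. For generic parameters the resulting product measures form a basis.

**Lemma 5.** Let $r=(x-y)/(x-qy)$, and take $\mathsf a,\mathsf c$ at the left site of the gate. In this basis $R(x,y)$ fixes $\circ\circ$ and $\bullet\bullet$. It makes the moves
$$\circ\bullet\to\bullet\circ\ \text{ with weight }\ r\,\frac{\mathsf a-q\mathsf c}{\mathsf a-\mathsf c},\qquad\bullet\circ\to\circ\bullet\ \text{ with weight }\ r\,\frac{q\mathsf a-\mathsf c}{\mathsf a-\mathsf c},$$
and leaves the word unchanged with the complementary weight.

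The matrix $K_1(x)$ changes the first rapidity from $x$ to $1/x$ and does not change the word. Its weight is $k_\circ=x(x-a)(1-cx)$ or $k_\bullet=x(x-c)(1-ax)$, according to the first letter.

The gate weights are the spin-$\frac12$ stochastic IRF weights of [B, §9.2], with dynamic parameter $e^{2\pi i\lambda}=\mathsf a/\mathsf c$. As in [B], their positivity is not needed.

*Proof.* For $\circ\bullet$, with $p$ the stated weight, the claim is
$$R\,\langle\tfrac x{\mathsf a}\rangle\langle\tfrac y{q\mathsf c}\rangle=(1-p)\langle\tfrac y{\mathsf a}\rangle\langle\tfrac x{q\mathsf c}\rangle+p\,\langle\tfrac y{\mathsf c}\rangle\langle\tfrac x{q\mathsf a}\rangle .$$
The components $00$ and $11$ agree. Each of the other two reduces to $r(x-qy)=x-y$, and so does the claim for $\circ\circ$. One checks directly that $K(x)\langle x/a\rangle=k_\circ\langle1/(ax)\rangle$. Exchanging $a$ and $c$ gives the remaining cases. ∎

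*Proof of Proposition 4(3).* We take generic parameters and generic $\xi$. We must show that the two operators
$$X=\mathbf t(x)-(qx^2)^{N+2}\,\mathbf t(1/(qx))\quad\text{and}\quad X=\mathbf t(0)-1-abcd\,q^{N-1}$$
vanish. Let $\nu_0$ be the word $\circ^N$, and let $\nu_j$ be the word with a single $\bullet$ at $j$.

*One dynamic particle.* The operator $\mathbf U_N$ multiplies $\circ^N\circ$ by $k_\circ$. It sends $\circ^N\bullet$ to $S_N\,\circ^N\!\bullet+\sum_jp_j\,\nu_j\circ$ for certain weights $S_N,p_j$. Put
$$r_j=\frac{\xi_j-x}{\xi_j-qx},\quad r_j'=\frac{1-x\xi_j}{1-qx\xi_j},\quad r_*=\frac{1-x^2}{1-qx^2},\quad\ell_j=\frac{a-cq^j}{a-cq^{j-1}},$$
and $\bar\ell_j=1+q-\ell_j=q/\ell_{j-1}$. By Lemma 5, $S_0=k_\bullet$ and
$$S_n=(1-r_n\ell_n)(1-r_n'\ell_n)k_\circ+r_nr_n'\ell_n\bar\ell_nS_{n-1}.$$
Since $r_n+r_n'-(1+q)r_nr_n'=r_*(1-qr_nr_n')$, induction gives
$$S_n=k_\circ(1-r_*\ell_n)+r_*\ell_n\,x(x-c/q)(1-qax)\prod_{j\le n}qr_jr_j' .$$
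Also $p_1=\big[r_1k_\bullet(1-r_1'\bar\ell_1)+(1-r_1\ell_1)k_\circ r_1'\big]\,\ell_1\prod_{j\ge2}r_j\ell_j$, and the bracket equals
$$\frac{(1-q)x^2(1-x^2)(\xi_1-a)(1-c\xi_1)}{(\xi_1-qx)(1-qx\xi_1)} .$$

*The trace.* Put $\bar c=cq^N$, and take the trace in the basis $\langle x/a\rangle,\langle x/\bar c\rangle$. The row vector $(x,y)$ annihilates $\langle x/y\rangle$. Define $\mu(y,y')=-y'\,(x,y)L\langle1/(y'x)\rangle$, so that
$$\mu(y,y')=(1-q^2x^2)(1+yy'bd/q)+x(1+bd)(qy-y')-(b+d)(y-qx^2y').$$
Then
$$x(a-\bar c)\operatorname{tr}(L\mathbf U_N)\,\nu_0=\big(\mu(a,\bar c)S_N-\mu(\bar c,a)k_\circ\big)\nu_0+\frac{\bar c}{qa}\,\mu(a,qa)\sum_jp_j\nu_j .$$

We have $\mu(a,qa)=(1-q^2x^2)(1-ab)(1-ad)$. So the coefficient of $\nu_1$ in $\mathbf t(x)\nu_0$ is, up to a factor independent of $x$,
$$x(1-x^2)(1-q^2x^2)\prod_{j\ge2}(\xi_j-x)(1-qx\xi_j).\tag{4}$$

Let $\tilde\mu(x)$ be $x^2$ times the value of $\mu(a,\bar c)$ at $1/(qx)$. Comparing the three terms of $\mu$ separately gives
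$$(1-qx^2)\frac{\mu(a,\bar c)-\mu(\bar c,a)}{\ell_N}-(1-x^2)\mu(a,\bar c)=(1-q^2x^2)\tilde\mu(x).$$
Hence the coefficient of $\nu_0$ in $\mathbf t(x)\nu_0$ is
$$\frac{H(x)-(qx^2)^{N+3}H(1/(qx))}{(a-\bar c/q)(1-qx^2)},\qquad H=(x-a)(1-cx)(1-q^2x^2)\,\tilde\mu\,\Pi .\tag{5}$$

Both (4) and (5) are fixed by $g(x)\mapsto(qx^2)^{N+2}g(1/(qx))$. At $x=0$ they equal $0$ and $1+abcd\,q^{N-1}$. So $X\nu_0$ has zero coefficients at $\nu_0$ and $\nu_1$.

*Conclusion.* The gate $R_j$ sends $\nu_{j+1}$ to $\nu_j$ with nonzero weight. By covariance, if the $\nu_j$-coefficient of $X\nu_0$ vanishes for all $\xi$, so does the $\nu_{j+1}$-coefficient. Thus $X\nu_0=0$.

Finally, as in [MN], the vectors $\prod_{j\in I}\mathbf T(\xi_j)\nu_0$, $I\subset\{1,\dots,N\}$, are generically a basis. It suffices to check this at $q=1$. There the gates are transpositions, $\mathbf T(\xi_j)$ is $\bar K(\xi_j)K(\xi_j)$ acting on site $j$, and $\langle\xi_j/a\rangle$ is generically not an eigenvector of it. Since $X$ commutes with every $\mathbf T(\xi_j)$, we get $X=0$. ∎

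## 4. The functional equation

From now on all $\xi_j=-1$. The matrix $\mathbf T(x)$ commutes with $M$, so it acts on the gap eigenvector by a scalar $T(x)$. By Lemma 3, $T$ is real on the real axis and continuous in the parameters. By Proposition 4,
$$\Delta_N=\frac{1-q}2\;x\,\partial_x\log\frac{T(x)}{F(x)}\Big|_{x=-1}.\tag{6}$$
Put
$$Z(x)=\omega(x)D(qx)=q^{N-1}\frac{(1+x)^{2N+1}(1-x)}{(1+qx)^{2N+1}(1-qx)}\,F(qx)\prod_{z\in\{a,b,c,d\}}(qx-z).$$
We assume $q(1+2abcd\,q^{N-1})<1$. This holds for $q=0$, and for large $N$ uniformly on compact sets of parameters.

**Proposition 6.** There are an entire real function $Q$ with $Q(0)=1$ and a real number $B$, both continuous in the parameters, such that
$$T(x)Q(qx)=Q(x)+Z(x)Q(q^2x),\tag{7}$$
$$Q(x)Q(1/x)=D(x)Q(qx)Q(q/x)+B\,h(x)^N(x^2,x^{-2})_\infty.\tag{8}$$

*Proof.* We have $T(0)=1+Z(0)$. So (7) is a fixed point equation for $(Q(x)-1)/x$. It is a contraction in the supremum norm on a small disc, because $qT(0)+q^2Z(0)<1$. Iterating (7) extends $Q$ meromorphically, and $Q$ is entire if it is regular at $\pm1/q$. With $z=qx$, Proposition 4(3) and (7) give
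$$Q(x)=\omega(x)\Big[\big(T(z)T(1/z)-D(z)\big)Q(qz)-T(1/z)Z(z)Q(q^2z)\Big].$$
The bracket vanishes to order $2N+1$ at $z=-1$ and vanishes at $z=1$. This cancels the poles of $\omega$. Continuity in the parameters follows from the construction and the maximum principle.

Let $q>0$ and $\mathcal W(x)=Q(x)Q(1/x)-D(x)Q(qx)Q(q/x)$. Use (7) at $x$ and at $1/(qx)$, together with $\omega(x)\omega(1/(qx))=1$. This gives $\mathcal W(x)=\omega(x)\mathcal W(qx)$. The function $h(x)^N(x^2,x^{-2})_\infty$ satisfies the same equation.

Their ratio is therefore invariant under $x\mapsto qx$ and $x\mapsto1/x$. In $q\le|x|<1$ it has at most simple poles, at $\pm q$ and $\pm q^{1/2}$. These points are fixed by $x\mapsto q^2/x$ or by $x\mapsto q/x$, so the orders there are even. Hence the ratio has no poles and is constant. The case $q=0$ follows by continuity. ∎

Define
$$G(x)=\frac{B\,h(x)^N(x^2,x^{-2})_\infty}{D(x)Q(qx)Q(q/x)},\qquad\psi(u)=\frac12\log u-\frac{u-1}{u+1}.$$
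The function $\psi$ is increasing on $[1,\infty)$, and $\psi(e^{2z})=z-\tanh z\sim z^3/3$ as $z\to0$.

**Lemma 7.** Suppose that $B>0$ and that $Q(qx)\neq0$ for $|x|\le1$. Let $1/u_j$ be the zeros of $Q$ in $|x|<1$, and let $\mathcal A$ list those of $a,b$ that exceed $1$. Put $\mathcal G(\varphi)=\log(1+G(e^{i\varphi}))\ge0$. Then
$$\frac{Q(x)}{F(x)Q(qx)}=\frac{\prod_j\mathfrak b_{u_j}(x)}{\prod_{z\in\mathcal A}\mathfrak b_z(x)}\exp\Big(\frac1{2\pi}\int_{-\pi}^\pi\frac{x\,\mathcal G(\varphi)}{e^{i\varphi}-x}\,d\varphi\Big),\qquad|x|<1,\tag{9}$$
$$\sum_j\log|u_j|-\sum_{z\in\mathcal A}\log z=\frac1{4\pi}\int_{-\pi}^\pi\mathcal G\,d\varphi,\tag{10}$$
$$\frac{2\Delta_N}{1-q}=\sum_{z\in\mathcal A}\psi(z)-\sum_j\operatorname{Re}\psi(u_j)-\frac1{8\pi}\int_{-\pi}^\pi\tan^2\frac\varphi2\;\mathcal G\,d\varphi.\tag{11}$$

*Proof.* By (8), the left side of (9) has squared modulus $1+G$ on the unit circle. So (9) and (10) are the Poisson–Jensen and Jensen formulas.

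By (7), that left side agrees with $T/F$ to high order at $-1$, where $G$ also vanishes to high order. Apply (6) to (9), using $x\partial_x\log\mathfrak b_u|_{x=-1}=\frac{u-1}{u+1}$. The integral contributes $-\frac1{8\pi}\int\mathcal G/\cos^2(\varphi/2)$. Combining this with one half of (10) gives (11). ∎

## 5. The gap solution of the TASEP

Let $q=c=d=0$. Then $Q=T$ is a polynomial, and (8) reads $Q(x)Q(1/x)=P(h(x))$, where
$$P(w)=D_0(w)-Bw^{N+1}(w-4),\qquad D_0(w)=\big((1+a)^2-aw\big)\big((1+b)^2-bw\big).$$
For $\operatorname{Im}w>0$ define, with principal arguments,
$$\Theta(w)=(N+1)\arg w+\arg(w-4)-\arg\big((1+a)^2-aw\big)-\arg\big((1+b)^2-bw\big).$$
All four terms, taken with their signs, are nonnegative.

**Proposition 8.** For all $N\ge2$ and $a,b\ge0$ we have $B>0$. The polynomial $P$ has a unique root $w_0$ in $[4,\min(h(a),h(b))]$, where $h(0)=\infty$, and this root is simple. Call the zero $x_0>0$ of $Q$ with $h(x_0)=w_0$ *special*.

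The nonspecial zeros of $Q$ in $|x|\le1$ are exactly $1/u$ and $1/\bar u$, where $|u|>1$, $\operatorname{Im}u>0$ and $\Theta(h(u))=2\pi$. In particular
$$0<\arg h(u)\le2\pi/(N+1).\tag{12}$$

*Proof.* **Step 1: $B\ne0$.** If $B=0$, then $Q$ is obtained from $F$ by inverting some of $a,b$, and the inverted parameters have product $1$. So $Q=F$, and (6) gives $\Delta_N=0$, which is false. Thus $B$ has constant sign, and $Q=\prod_{j=1}^{N+2}(1-u_jx)$, where the $h(u_j)$ are the roots of $P$.

**Step 2: the limit $a=b\to\infty$ at fixed $N$.** The closed TASEP has $N+1$ absorbing states. To first order in $\alpha=\beta\sim1/a$, the particle number performs a simple random walk on $\{0,\dots,N\}$. Degenerate perturbation theory gives
$$a\Delta_N\to2-2\cos\frac\pi{N+1}.$$
Every limit of the normalized eigenvector is supported on the absorbing states. By its definition, $\mathbf T(x)/a^2\to x^2R_{N-1}\cdots R_1R_1\cdots R_{N-1}$, and these gates fix the absorbing states. Hence $Q(x)/a^2\to x^2$. So $u_1,u_2\to\infty$ with $u_1u_2\sim a^2$, and all other $u_j\to0$.

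All roots of $P$ therefore tend to infinity. If one of them were $o(a)$, then $|B|a^{N-2}\to\infty$ and all of them would be $o(a)$. This contradicts $u_1u_2\sim a^2$. So $1/u_1$, $1/u_2$ and the other $u_j$ are all $O(1/a)$.

By (6), $2\Delta_N=\sum_j\frac{u_j}{1+u_j}-\frac{2a}{1+a}$. Also $\sum_j\frac{u_j}{(1+u_j)^2}=-P'(0)/P(0)=\frac{2a}{(1+a)^2}$. Subtracting,
$$2\Delta_N=\sum_j\frac{u_j^2}{(1+u_j)^2}-\frac{2a^2}{(1+a)^2}=\frac4a-\frac2{u_1}-\frac2{u_2}+O(a^{-2}).$$
It follows that $u_{1,2}/a\to e^{\pm i\pi/(N+1)}$, and so $\Theta(h(u_1))\to2\pi$. At a nonreal root of $P$ we have $\Theta\equiv\arg B\pmod{2\pi}$. Hence, for large $a=b$, we have $B>0$ and $\Theta(h(u_1))=2\pi$.

**Step 3: continuation.** Now $B>0$ for all $a,b$. So $P>0$ on $[0,4)$. On $[4,\min(h(a),h(b))]$ we have $P'<0$, and $P$ goes from a nonnegative to a nonpositive value. This gives $w_0$, which is continuous in $a,b$.

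Since $h$ maps the unit circle onto $[0,4]$, no nonspecial zero meets that circle. So exactly two nonspecial zeros lie inside it. They satisfy $\Theta=2\pi$ for as long as they are nonreal.

Suppose they become real for the first time along some path of parameters. By (12), $w=h(u)>4$, and hence $D_0(w)>0$. The limiting value $\Theta=2\pi$ forces both factors of $D_0(w)$ to be negative. So $u>\max(a,b,1)$, and (11) gives $\Delta_N<0$. This is a contradiction. ∎

## 6. Proof of Theorem 1

### 6.1 The limiting problem

Let $\Gamma_m$ be the arc traced by $s$ in (1). On it $\kappa(-s^2)^{1-m}e^{s^2}=-1$. So $\tau=\log\kappa$ satisfies $d\tau=-2(s+(1-m)/s)\,ds$. Since $|s|>1$ and $\operatorname{Re}s>0$, the variable $\tau$ is a coordinate on $\Gamma_m$, and $\operatorname{Re}s$ is strictly decreasing in it. Thus
$$J(\tau)=\frac1{8\pi}\int\Lambda\,dy-\operatorname{Re}s$$
is strictly increasing.

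We have $y\,\partial_y\Lambda=2(1-m-y^2)\partial_\tau\Lambda$. An integration by parts shows that the expression in braces in (1) has $\tau$-derivative $-J/2$. We will see that $J$ vanishes at some point $s_m\in\Gamma_m$. That point is then unique, it is the maximizer, and
$$C_m=-\frac13\operatorname{Re}s_m^3-\frac1{8\pi}\int y^2\Lambda\,dy.\tag{13}$$

To see that $C_m>0$, take $\theta=\pi/2$. Then $W=it$ with $t=(3-m)\pi/2$, and $\kappa=t^{m-1}$. The first term in (1) is $\sqrt{t/2}\,(t/3+m-1)>0.8$. The subtracted term is less than $0.5$. This follows from $\Lambda\le\kappa y^{2-2m}e^{-y^2}$ and, for $m=2$, from $\int\Lambda\le\int\log(1+\kappa y^{-2})\,dy=2\pi\sqrt\kappa$.

### 6.2 Passing to the limit

Fix $r_0\in(q,1)$ and put $Q_0(x)=(ax,bx,cx,dx)_\infty$. Along the $\sigma$-path, consider two conditions.

- **(i)** $|Q/Q_0-1|\le\frac12$ on $|x|\le r_0$.
- **(ii)** The zeros of $Q$ in $|x|<1$ are exactly $1/u$ and $1/\bar u$, with $\operatorname{Im}u>0$. We then write $s=\frac{\sqrt N}2\log u$.

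Under (i), $G=Bh^{N+1}(4-h)^{1-m}g$. Here $g$ and $1/g$ are holomorphic and uniformly bounded on a fixed annulus around the unit circle, and $g>0$ on the circle. Put $\kappa_N=4^{N+2-m}N^{m-1}Bg(1)$. Then
$$G(e^{2z/\sqrt N})=\kappa_N(-z^2)^{1-m}e^{z^2}(1+o(1))\tag{14}$$
locally uniformly in $z$. Since $\cos t\le e^{-t^2/2}$ for $|t|\le\pi/2$, we also have
$$|G(e^{2iy/\sqrt N})|\lesssim|\kappa_N|\,y^{2-2m}e^{-y^2}\cos^2(y/\sqrt N),\qquad|y|\le\pi\sqrt N/2.\tag{15}$$

**Lemma 9.** Suppose (i) and (ii) hold along a sequence $N\to\infty$, $\sigma=\sigma_N$, and that $s$ converges to a point of $\Gamma_m$. Then $J$ vanishes at that point, so it is $s_m$. Moreover $\kappa_N$ has a positive limit, $Q/Q_0\to1$ uniformly on $|x|\le r_0$, and $N^{3/2}\Delta_N/(1-q)\to C_m$.

*Proof.* By (8), $G(u)=-1$. So (14) gives $\kappa_N\to\kappa>0$, and Lemma 7 applies. Substitute $\varphi=2y/\sqrt N$ and use dominated convergence, justified by (15). Equation (10) becomes $J=0$. Equation (11) gives the limit (13).

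By (9), $(Q/Q_0)(x)=(Q/Q_0)(qx)\,(1+O(|x|N^{-1/2}))$ on $|x|\le r_0$. Iterating gives $Q/Q_0\to1$. ∎

### 6.3 The start of the path

At $\sigma=0$, Proposition 8 gives (ii). Indeed, the special zero is not in $(0,1)$: if $m=0$ then $Q(1)=F(1)>0$, and if $m\ge1$ the special zero equals $1$. Condition (i) was used above only to control $Q(qx)$, which now equals $1$. So (14), (15) and Lemma 9 hold without it.

Put $w=h(u)$ and $W_N=N(w-4)/4$. We claim that $W_N$ is bounded. Otherwise, by (12), $N(|w|-4)\to\pm\infty$ along a subsequence, and $|W_N|\asymp N\big||w|-4\big|$. We use $B=|D_0(w)|/(|w|^{N+1}|w-4|)$.

- In the case $+\infty$, we get $\kappa_N\lesssim(4/|w|)^{N-1}|W_N|^{m-1}\to0$. But $\sqrt N\log|u|\to\infty$, because $|w|\le h(|u|)$.
- In the case $-\infty$, we get $\kappa_N\gtrsim(4/|w|)^N|W_N|^{m-1}\to\infty$. But $w$ is within $O(1/N)$ of $[0,4]$, so $\sqrt N\log|u|=O(1)$.

Both cases contradict (10), in view of (14) and (15).

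So $s$ is bounded and $W_N=s^2(1+o(1))$. The equation $\Theta(w)=2\pi$ becomes
$$\operatorname{Im}W_N=\pi+(1-m)(\pi-\arg W_N)+o(1).$$
Every limit point of $s$ is therefore on $\Gamma_m$, unless $m=2$ and $\arg W_N\to0$ along a subsequence. In that case $\operatorname{Re}\psi(u)>0$, and (11) gives $\Delta_N<0$, which is impossible.

Lemma 9 now shows that $s_m$ exists, that $s\to s_m$, and that (i) holds for large $N$.

### 6.4 Continuation

Choose $\epsilon>0$ so small that every $s$ with $|s-s_m|\le\epsilon$ and $(-s^2)^{1-m}e^{s^2}\in\mathbb R$ lies on $\Gamma_m$. Let $\Sigma_N$ be the set of $\sigma\in[0,1]$ at which (i), (ii) and $|s-s_m|\le\epsilon$ hold. It contains $0$ for large $N$.

Take any sequence $\sigma_N\in\Sigma_N$. Since $G(u)=-1$ and $\kappa_N$ is real, (14) puts all limit points of $s$ on $\Gamma_m$. So Lemma 9 applies. Hence, for large $N$, both inequalities are strict on $\Sigma_N$, and $\kappa_N$ is bounded below there by a positive constant.

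Wherever $B>0$ and $Q(qx)\ne0$ for $|x|\le1$, equation (8) determines the zeros of $Q$ on the unit circle. There are none if $m=0$, and there is just a simple zero at $1$ if $m\ge1$. So the number of zeros in the open disc is locally constant in $\sigma$.

It follows that $\Sigma_N$ is open and closed. Thus $1\in\Sigma_N$, and Lemma 9 proves Theorem 1. ∎

## 7. Regions I and II

Let $a>1$. For a triple $\mathbf u$ put
$$T_{\mathbf u}=F\,\frac{\mathfrak b_{u_1}\mathfrak b_{u_2}\mathfrak b_{u_3}}{\mathfrak b_a},\qquad Q_{\mathbf u}(x)=\prod_{n\ge0}T_{\mathbf u}(q^nx)=(x/a,bx,cx,dx)_\infty\prod_i\frac{(u_ix)_\infty}{(x/u_i)_\infty}.$$
With $T_{\mathbf u}$ in place of $T$, the right side of (6) equals $(1-q)E(\mathbf u)$. Call a quantity *negligible* if it is $O(\rho^N)$ for some $\rho<1$.

### 7.1 Compactness

**Lemma 10.** Suppose that $N\to\infty$, the parameters converge, and $T\to T_\infty$ uniformly on $|x|\le r$. Assume $1<r<q^{-1/2}$ for the limiting $q$.

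1. On this disc, $Q(x)-T(x)Q(qx)$ is negligible and $Q(x)\to\prod_{n\ge0}T_\infty(q^nx)$.
2. $T(x)T(1/x)-D(x)$ is negligible on compact subsets of $1/r<|x|<r$.
3. Suppose $Q(1/v_N)=0$, $v_N\to v$, $|v|>1$ and $|(v_N^2)_\infty|\ge N^{-2}$. Suppose $|h(v)|=h(V)$ with $V>\max(1,q|v|)$. Then $Q$ converges locally uniformly on $|x|<V$, and $T$ does so on $|x|<\min(V,q^{-1/2})$.

*Proof.* We have $|h(x)|<|h(qx)|$ exactly when $|x|<q^{-1/2}$. So $Z$ is negligible on compact subsets of that disc. Part 1 follows from the contraction in Proposition 6 and iteration of (7).

The function in part 2 is bounded and has a zero of order $2N+2$ at $-1$. It is negligible near $-1$ by the Schwarz lemma, and hence on compact sets by the two-constants theorem.

For part 3, solve (8) for $Q(x)$ on circles $|x|=R$ on which $\lim Q(1/x)$ has no zero. Induction on the radius gives, for all but finitely many $R>1$,
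$$\max_{|x|\le R}|Q(x)|\lesssim_R1+|B|h(R)^N.$$
Choose such an $R$ between $\max(1,q|v|)$ and $V$. Then (8) at $x=v_N$ gives
$$N^{-2}|B||h(v_N)|^N\lesssim1+|B|h(R)^N.$$
So $|B|\lesssim N^2|h(v_N)|^{-N}$, and $Q$ is locally bounded on $|x|<V$. By (7) and the maximum principle, $T$ is locally bounded on $|x|<\min(V,q^{-1/2})$. Vitali's theorem finishes the proof. ∎

For the rest of §7, assume the strict inequalities of region I or II. They persist along the $\sigma$-path. Put
$$\theta_N=\frac\pi N\cdot\frac{U+1}{U-1},\qquad\text{and note that}\quad\arg h(Ue^{i\theta})=\frac{U-1}{U+1}\,\theta+O(\theta^3).$$

### 7.2 The start of the path

Let $\sigma=0$, take $u$ from Proposition 8, and put $w=h(u)$. Since $Q(1)=(1-a)(1-b)$, the special zero lies in the open disc exactly when $b<1$. Put $u_1=1/x_0$ in that case, and $u_1=1/b$ otherwise. By (10), $u_1|u|^2\ge a$.

Together with (12), this shows that $\max(|w|,w_0)$ exceeds $4$ by a fixed amount. Hence $B\lesssim\max(|w|,w_0)^{-N}$, and $G$ is negligible on the unit circle. By (10) again, $u_1|u|^2\to a$.

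If $b\ge1$, it follows that $u\to\sqrt{ab}$. If $b<1$, we take subsequential limits in
$$|w|^{N+1}|w-4|\,D_0(w_0)=w_0^{N+1}(w_0-4)\,|D_0(w)|.$$

- If $\lim w<\lim w_0$, then $D_0(\lim w)=0$. This is impossible, since $w_0\le\min(h(a),h(b))$.
- If $\lim w>\lim w_0$, then $D_0(w_0)\to0$, and so $u_1\to1/b<a^{1/3}$.
- If the limits agree, then $u_1\to a^{1/3}\le1/b$.

In all cases $(u_1,u,\bar u)\to\mathbf u^*$. By (9) and (8), $T\to T_{\mathbf u^*}$ on a neighbourhood of the closed unit disc.

The equation $\Theta(w)=2\pi$ now gives $\arg u\sim k\theta_N$. Indeed, the last two terms of $\Theta$ have total limit $0$ in region II. In region I with $b<a$ their total limit is $\pi$, because $h(b)<h(U)<h(a)$. If $b=a$, then (10) gives $|u|-a=O(4^NB)=O(|u-a|^2)$. So $\arg(u-a)\to\pi/2$, and the total limit is again $\pi$.

### 7.3 Continuation

Fix $r>1$ close to $1$, with $r<\min(U,q^{-1/2})$. We require that along the path $F$ and $T_{\mathbf u^*}$ have no zeros in $1/r\le|x|\le r$, apart from $x=1$ when $b=1$. For small $\epsilon$, consider the condition

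**(H)** $|T-T_{\mathbf u^*}|\le\epsilon$ on $|x|\le r$, and $T$ has zeros $1/u,1/\bar u$ near $1/U$ with $|\arg u-k\theta_N|\le\theta_N/2$.

Let $[0,\sigma_N]$ be the maximal interval on which (H) holds. We show that along any sequence of points of these intervals,
$$\max_{|x|\le r}|T-T_{\mathbf u^*}|\to0,\qquad\theta:=\arg u=k\theta_N+O(N^{-2}).\tag{16}$$
By continuity, this forces $\sigma_N=1$ for large $N$. In proving (16) we may pass to convergent subsequences.

If $b<1$, let $1/u_1$ be the third zero of $T$ in the unit disc. It is real. If $b\ge1$, put $u_1=1/b$. Let $\mathbf u=(u_1,u,\bar u)$. Then $T=T_{\mathbf u}e^\phi$, with $\phi$ holomorphic and bounded on $|x|\le r$, and $\phi(0)$ negligible. For $b=1$ this uses $T(1)=F(1)=0$.

Since $\mathfrak b_z(x)\mathfrak b_z(1/x)=z^2$, Lemma 10(2) shows that
$$\phi(x)+\phi(1/x)+2\log(u_1|u|^2/a)$$
is negligible near the unit circle. Comparing Laurent coefficients, we find that
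$$\phi\ \text{ (near the closed unit disc)},\qquad u_1|u|^2-a,\qquad\frac{\Delta_N}{1-q}-E(\mathbf u)\tag{17}$$
are all negligible.

By Lemma 10(1) and Rouché's theorem, $Q$ has zeros at negligible distance from those of $T$ in the unit disc. Also $|(u^2)_\infty|\gtrsim1/N$, by (H). So Lemma 10(3) applies with $V=\lim|u|$, which is close to $U$.

**Region II.** Here $1<U^2<1/q$. So none of $D(x)$, $(x^2,x^{-2})_\infty$, $Q_{\mathbf u^*}(qx)$ and $Q_{\mathbf u^*}(q/x)$ vanishes at $U$. Near $U$, therefore, $G/(Bh^N)$ has a bounded holomorphic logarithm. Since $G=-1$ at the reciprocals of the zeros of $Q$,
$$N\log\frac{h(u)}{h(u_1)}+O(|u-u_1|)\in2\pi i\mathbb Z.$$
The real part gives $|u|-u_1=O(N^{-2})$. By (17), both numbers are $U+O(N^{-2})$. The imaginary part and (H) then give (16).

**Region I.** Here $b^4>a^{-1}\cdot q^2a=q^2$ and $bU>1$. So $1/b<\min(V,q^{-1/2})$. If $b<1$, we may therefore apply Lemma 10(2) on a larger annulus, at $x=1/u_1$. It shows that $u_1-1/b$ is negligible.

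Thus, with negligible error, we may take $\mathbf u=(1/b,u,\bar u)$ with $u=Ue^{i\theta}$. This proves the first half of (16). The difference $Q-Q_{\mathbf u}$ is negligible near $0$, by the contraction in Proposition 6. By the three circles theorem, it is negligible on compact subsets of $|x|<U$. We compute
$$(1-a/u)(1-b/u)=-(a+b-2U\cos\theta)/u,$$
$$Q_{\mathbf u}(qu)Q_{\mathbf u}(q/u)=\frac{(qu^2,\ qab,\ qe^{-2i\theta})_\infty}{(q/u^2,\ q/(ab),\ qe^{2i\theta})_\infty}\prod_{z\in\{1/a,1/b,c,d\}}(qzu,\ qz/u)_\infty .$$
Using $bU>1$ and $qU<b$, we get
$$\frac{D(u)Q_{\mathbf u}(qu)Q_{\mathbf u}(q/u)}{(u^2,u^{-2})_\infty}=(qab)_\infty\,(a+b-2U\cos\theta)\,S(\theta).$$
Here $S$ is smooth near $0$, and $S(0)$ is real and nonzero, uniformly in $\sigma$.

Suppose first that $|(qab)_\infty|\ge N^{-10}$. Then all the factors above are bounded below by powers of $N$, so negligible errors are also relatively negligible. Evaluate (8) at the zero of $Q$ next to $1/u$. Since $B$ is real, we get $N\arg h(u)\in\pi\mathbb Z+O(1/N)$. With (H), this gives (16).

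Otherwise $\sigma$ is within $O(N^{-10})$ of one of the finitely many zeros of $(qab)_\infty$, all of which are simple and positive. The previous case then applies at $\sigma-N^{-9}$. By (L2), the values of $\Delta_N/(1-q)$ at the two points differ by $O(N^{-8})$. Under (H) we have $\partial_\theta E(\mathbf u)\asymp1/N$. So, by (17), the two values of $\theta$ differ by $O(N^{-7})$. This proves (16).

Finally, in both regions, Taylor expansion in the variables $\log u_i$ gives
$$E(\mathbf u)=E(\mathbf u^*)+\frac{U(U-1)}{(U+1)^3}\,\theta^2+O(N^{-3}).$$
With (16) and (17) at $\sigma=1$, this proves (2). ∎

## 8. Regions III and IV

Fix $q>0$, $c$, $d$, and $a>q^{-3/2}$ with $a^2\notin q^{\mathbb Z}$. We now vary $b$. By (L1), we may pass to a subsequence along which $\Delta_N/(1-q)\to g(b)$ locally uniformly in $b>0$.

Call $b$ *good* if $T\to T_{\mathbf u^*(b)}$ locally uniformly on $|x|<q^{-1/2}$. By §7, every $b\in(q^2a,a]$ is good. The following claim then implies that every $b\in[0,a]$ is good.

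**Claim.** Let $0\le b_*\le q^2a$, and suppose that every $b\in(b_*,a]$ is good. Then, for some $\eta>0$, every $b\ge0$ in $[b_*-\eta,b_*]$ is good.

Fix $r\in(1,q^{-1/2})$. Take $\epsilon$ small, and then $\eta$ much smaller. For each large $N$, decrease $b$ from $b_*+\eta$ to $\max(b_*-\eta,0)$, but stop early if $\max_{|x|\le r}|T-T_{\mathbf u^*(b_*)}|$ reaches $\epsilon$. A *limit state* is a subsequential limit $(b,T_\infty)$ of points of these paths.

We show first that all limit states tend to $T_{\mathbf u^*(b_*)}$ as $\eta\to0$, so that the paths do not stop early. We then identify the limit states with $b\le b_*$.

### Form of the limit states

By Lemma 10(2), $|T_\infty|=|F|$ on the unit circle. Also $T_\infty(0)=1$. So $T_\infty$ is determined by its zeros in the closed unit disc. If $b_*\ne1$, Rouché's theorem therefore gives
$$T_\infty=T_{\mathbf u},\qquad u_1u_2u_3=a,\qquad\mathbf u\text{ close to }\mathbf u^*(b_*),$$
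with $u_1=1/b$ if $b_*>1$.

The same holds, with $u_1=1/b$, if $b_*=1$. In that case the zero of $T_\infty$ near $1$ is a zero of $D$, so it is $b$ or $1/b$. If it were $1/b\ne b$, then $T_\infty=F\mathfrak b_{u_2}\mathfrak b_{u_3}/\mathfrak b_a$. This would give $T_\infty(1)/F(1)<0$, contrary to Proposition 4(1).

Since $(qa)^2\notin q^{\mathbb Z}$, Lemma 10(3) applies to each $u_i$ near $qa$. So $Q$ converges on a disc of radius close to $qa$, and $T$ converges on $|x|<q^{-1/2}$. In particular:

- **(A)** If $u_3$ is real, then $Q_{\mathbf u}$ has no pole in $|x|<u_3$.
- **(B)** $T_{\mathbf u}$ has no pole in $|x|<q^{-1/2}$.

By (B), $u_1=1/b$ whenever $b_*>q^{1/2}$.

### Case 1: $b_*=q^2a$

Here $Q$ has two zeros $1/v_2,1/v_3$ near $1/(qa)$. On a small disc around $qa$, the denominator of $G$ has exactly one zero $\zeta$. It is real, and $\zeta=b/q+o(1)$. Counting zeros in (8) shows that $B\neq0$. So on that disc
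$$G(x)=\pm\frac{e^{\ell(x)}}{\zeta-x},\qquad\ell'=N\frac{h'}h+O(1),$$
with $\ell$ holomorphic and real on the real axis. The function $1+G$ vanishes at $v_2$ and $v_3$, counted with multiplicity.

If these points are nonreal, let $v$ be the one in the upper half-plane. Then
$$j=\frac1\pi\big(\operatorname{Im}\ell(v)-\arg(\zeta-v)\big)$$
is a positive integer, and it is locally constant in $b$. If $j\ge2$, then $\operatorname{Im}\ell(v)\ge\pi$, so $\operatorname{Im}v\gtrsim1/N$. Hence the part of the path on which $j\ge2$ is open and closed. At the start $j=1$, by (16). So throughout the path, either $v_2,v_3$ are real or $j=1$. In particular their imaginary parts are $O(1/N)$.

Every limit state thus has real $u_2\le u_3$, with $u_2u_3=ab$. If $u_2<u_3$, then by (A) the pole of $Q_{\mathbf u}$ at $u_2$ must cancel. The only zero of the numerator near $qa$ is $b/q$. So $(u_2,u_3)$ is $(b/q,qa)$ or $(\sqrt{ab},\sqrt{ab})$, and the paths do not stop early.

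The second option is impossible for $b<b_*$. There $\lim\zeta<\sqrt{ab}$. On a small disc around $\sqrt{ab}$, the function $\ell(x)-\log(x-\zeta)$ has derivative with positive real part, so it is univalent. But it vanishes at both $v_2$ and $v_3$, counted with multiplicity, whether they are real or have $j=1$. This proves the Claim in Case 1.

### Case 2: $q^{1/2}<b_*<q^2a$

Here $u_2<u_3$ are real. They are determined by $u_2u_3=ab$ and $E(\mathbf u)=g(b)$, because $ab>1$ and
$$f(u_2)+f(u_3)=1-\frac{ab-1}{1+ab+u_2+u_3}.$$
So $u_2$ is a continuous function of $b$. By continuity from the right, it equals $b_*/q$ at $b_*$. Hence the paths do not stop early.

For $b<b_*$ close to $b_*$ we have $ab\notin q^{\mathbb Z}$. Cancellation of the pole at $u_2$, required by (A), then gives $u_2=b/q$ or $u_2^2\in q^{\mathbb Z}$. By continuity, either $\mathbf u=\mathbf u^*(b)$ for all these $b$, or for all of them
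$$\mathbf u=(1/b,\ b_*/q,\ qab/b_*).\tag{18}$$
Suppose (18) holds. Since $-uf'(u)=1/h(u)$, the one-sided derivatives of $g$ satisfy
$$b_*\big(g'(b_*+)-g'(b_*-)\big)=\frac1{h(b_*/q)}-\frac1{h(qa)}>0.$$
This contradicts (L1), and proves the Claim in Case 2.

### Case 3: $b_*\le q^{1/2}$

Here $u_1,u_2$ are near $q^{-1/2}$, and $u_3$ is real. We first show that $u_1$ and $u_2$ are real.

Let $z$ be a zero of $Q(qx)$ near $q^{-1/2}$ with $\operatorname{Im}z>0$. By (7), $Z(z)Q(q^2z)=-Q(z)$. On a small disc around $q^{-1/2}$, the function $Q(q^2x)$ has no zeros. Each of $Q(x)$ and $Z(x)(h(qx)/h(x))^N$ has at most one zero there, which is real. After these zeros are divided out, all three functions have bounded logarithmic derivatives. So their arguments have bounded oscillation on the upper half-disc, uniformly along the path.

Consequently $N\arg(h(z)/h(qz))$ varies by $O(1)$ on any part of the path on which $z$ is nonreal. This quantity is comparable to $N\operatorname{Im}z$. Such a part begins either at a real $z$, or at $b_*+\eta$, where $\operatorname{Im}z=o(1)$. So $\operatorname{Im}z\to0$ uniformly, and $u_1,u_2$ are real.

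By (A), $\{u_1,u_2\}\subset\{1/(qu_1),1/(qu_2),1/b\}$ as multisets. So either $u_1u_2=1/q$, or $\{u_1,u_2\}=\{1/b,q^{-1/2}\}$. In the first case, (B) shows that either $u_1=u_2=q^{-1/2}$, or $b>q^{1/2}$ and $\{u_1,u_2\}=\{1/b,b/q\}$. The options involving $1/b$ occur only if $b_*=q^{1/2}$. All options are within $O(\eta)$ of $\mathbf u^*(b_*)$, so the paths do not stop early.

For $b\le b_*$, the only alternative to $\mathbf u^*(b)$ is (18) with $b_*=q^{1/2}$. For $b<b_*$ close to $b_*$, the two triples have different values of $E$. By continuity of $g$, the same one occurs for all such $b$. The derivative computation of Case 2 excludes (18). This completes the proof of the Claim.

### End of the proof of Theorem 2

By (6), $\Delta_N\to(1-q)E(\mathbf u^*)$ at every good $b$. Every subsequence has a further subsequence of the kind used above, so this convergence holds along the full sequence.

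For fixed $q,b,c,d$, §§7–8 have now proved the limit for all but countably many $a\ge b$ with $a>1$. The function $E(\mathbf u^*)$ is continuous in $a$. The uniform Lipschitz bound in (L1) gives the limit for the remaining values. ∎
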